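\documentclass[11pt,leqno]{article}
\usepackage{a4wide,amssymb,amsmath,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spd}{\operatorname{Spd}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pr}{\operatorname{pr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
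\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{\textbf{Localizing Herr complexes on the Fargues--Fontaine curve}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a $p$-adic field $L$ and coefficients in a nonarchimedean field of characteristic $p$ we view the Herr complex of a $(\varphi_L,\Gamma_L)$-module as a complex of sheaves on the Fargues--Fontaine curve. We show that its support is the zero locus of a Sen determinant. If this determinant is nonzero, the first Galois cohomology group splits canonically into local summands, one for each zero, of dimension equal to the order of vanishing. This refines Tate's Euler characteristic formula and local duality. Finally, for odd $p$, we extend the splitting to nearby representations in characteristic zero, where it decomposes the Bloch--Kato subspace $H^1_g$ and the $L$-analytic cohomology.
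\end{abstract}

\tableofcontents

\section{Introduction}

Let $L$ be an extension of $\Qp$ of finite degree $d$. Fontaine's theory \cite{Fo} replaces a representation $V$ of its absolute Galois group $G_L$ by a module with a Frobenius $\varphi$ and an action of a $p$-adic Lie group $\Gamma$. Herr \cite{Her} showed that Galois cohomology is the cohomology of these two actions. In this way he, and later Liu \cite{Liu}, reproved Tate's formula
\[
\textstyle\sum_i(-1)^i\dim H^i(G_L,V)=-d\dim V .
\]
The theory has been extended to perfect coefficient rings \cite{KLI,KLII} and to families \cite{BeCo,KPX}. Bellovin \cite{Bel1,Bel2} allows the base of a family to contain analytic points of characteristic $p$. Such points form the boundary of deformation spaces and of eigenvarieties.

For Lubin--Tate towers Schneider and Venjakob \cite{SV} compare the various categories of $(\varphi_L,\Gamma_L)$-modules and their Herr complexes. They prove the first half of Tate's calculation \cite{Ta}, the vanishing of cohomology above the tower, for the tilt $\Cp^\flat$ in place of $\Cp$. They deduce that the Herr complexes over the perfect rings compute Galois cohomology, which the overconvergent ones in general do not \cite{FX}. The second half of Tate's calculation, as completed by Sen \cite{Sen}, concerns the group $\Gamma$ itself: its cohomology vanishes unless zero is an eigenvalue of the Sen operator.

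In this article we prove a counterpart of this second half in characteristic $p$, and obtain from it an additional structure on Galois cohomology. Let $V$ be an $n$-dimensional representation of $G_L$ over a complete algebraically closed field $F$ of characteristic $p$. Its $(\varphi_L,\Gamma_L)$-module is an equivariant vector bundle on a perfected punctured disc over $F$. The orbit space of this disc is the topological space of the Fargues--Fontaine curve $X_L$ of the \emph{coefficient} field $F$, so the Herr complex can be localized on $X_L$. We attach to $V$ a Sen determinant $\Delta(V)$, which is a section of the line bundle of degree $nd$ on $X_L$. It is nonzero for almost all twists of any given $V$. Our main result (Theorem \ref{thm:main} and Corollary \ref{cor:galois}) says that, if $\Delta(V)\neq0$, the localized Herr complex is concentrated in degree one and at the zeros of $\Delta(V)$, and that
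\begin{equation}\label{f:main}
H^1(G_L,V)=\bigoplus_{y\in X_L}H^1_y(V),\qquad \dim_FH^1_y(V)=\ord_y\Delta(V).
\end{equation}
There is no restriction on $p$, $L$ or $n$, and the result holds for non-\'etale modules as well. Thus the number $nd$ in Tate's formula is the degree of a divisor, and each point of this divisor contributes its own subspace. The decomposition \eqref{f:main} is functorial, and it is orthogonal for Tate duality. Moreover, Frobenius can be removed from the Lubin--Tate Herr complex: $H^1(G_L,V)$ is the cohomology of $\Gamma_L$ alone on one fundamental annulus. If $\Delta(V)=0$, for instance if $V$ has finite image, then the support is the whole curve and we obtain no decomposition.

In the last section we return to characteristic zero, for $p\neq2$. We show that \eqref{f:main} extends to a neighbourhood in any family of mixed characteristic. At every $p$-adic point of this neighbourhood the Bloch--Kato subspace $H^1_g$ is the direct sum of its intersections with the summands. The same holds for the subspace of $L$-analytic classes, which are overconvergent by \cite{Be16} (Theorem \ref{thm:family} and Corollary \ref{cor:BK}).

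Several ideas come from earlier work. For the geometric description of $G_L$ by a punctured disc see \cite{Wei,SW}. Concentrating cohomology at the zeros of a section is the idea of Witten's deformation \cite{Wit}. The closest nonarchimedean results known to us are the index theorems for $p$-adic differential equations of Robba \cite{Rob}, Poineau and Pulita \cite{PP} and Kedlaya \cite{Ked}, which express an index by radii of convergence. Section \ref{sec:decomp} is the Tate--Sen method in the form of \cite{ChCo,BeCo}; see \cite{Bel1,BR,Por} for versions in characteristic $p$. In section \ref{sec:sen} we replace the missing Lie algebra action by congruences between traces of cyclic matrix products. Congruences of this kind occur in \cite{As} and underlie noncommutative Witt vectors \cite{Kal}. The central step is Lemma \ref{lem:key}, which compares the elementary divisors of $\gamma-1$ in characteristic $p$ and in characteristic zero.

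\section{Notation}\label{sec:notation}

Let $q$ be the cardinality of the residue field of $L$. Let $F$ be an algebraically closed field of characteristic $p$, complete for a nontrivial nonarchimedean absolute value, with ring of integers $o_F$ and residue field $k_F$. Representations and group cohomology are continuous. Zeros are counted with multiplicities.

The absolute values at all rank one points are normalized so as to extend that of $F$, and on untilts by $|f^\sharp|=|f|$. In particular $|p|$ depends on the point. We write $\|\ \|$ for supremum norms, for the maximum norms on vectors and matrices, and for operator norms. Roots and the map $\sharp$ are applied to matrices entry by entry. We often use
\begin{equation}\label{f:sharp}
|(f\pm g)^\sharp-(f^\sharp\pm g^\sharp)|\leq|p|\max(|f|,|g|).
\end{equation}

Let $Y\subset\Spa W(o_F)$ be the locus where $p[\varpi]\neq0$, for a pseudo-uniformizer $\varpi$ of $F$, and let $\varphi_F$ be its Frobenius. For a finite extension $K$ of $\Qp$ put $Y_K=Y\times_{\Qp}\Spa K$ and $X_K=Y_K/\varphi_F^{\mathbb Z}$. The components of $Y_K$ correspond to the embeddings of the residue field $k$ of $K$ into $F$. Formulas involving a coordinate are to be read on each component separately. We use the following results of \cite{FF}, in which $\pi$ is a prime element of $K$.
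\begin{itemize}
\item[(F1)] Classical points have algebraically closed residue fields with tilt $F$. A nonzero element of $\cO(Y_L)^{\varphi_F=p^i}$ is nonzero on every component and has $id$ zeros on $X_L$, all of them classical.
\item[(F2)] For $z\in F$ with $0<|z|<1$ the function $\pi-[z]$ has exactly one zero, and the Teichm\"uller map from $o_F$ to $(W(o_F)\otimes_{W(k)}o_K)/(\pi-[z])$ is surjective. Every nonzero function on a connected closed annulus in $Y_K$ is a finite product $[c]\pi^r(1+h)\prod_i(\pi-[z_i])$ with $c\in F^\times$, $r\in\mathbb Z$ and $\|h\|<1$.
\end{itemize}

Let $\cY_K=\Spa F\times_{\Fp}\Spd K$ be the diamond of $Y_K$, and let $\cO^\flat$ be the structure sheaf of characteristic $p$ on its $v$-site \cite{SW}. Let $\varphi$ be the $p$-Frobenius of the second factor. Since $\varphi\varphi_F$ is the absolute Frobenius, $\cX_K=\cY_K/\varphi^{\mathbb Z}$ has the same topological space as $X_K$. A \emph{$(\varphi_L,\Gamma_L)$-module over $F$} is a locally free $\cO^\flat$-module $M$ of finite rank on $\cX_L$. We write $\mathscr H^i(M)$ for the sheaf on the topological space $X_L$ associated with $\cW\mapsto H^i(\cW,M)$, where cohomology is $v$-cohomology. The stalk of $\mathscr H^1(M)$ at $y$ is denoted by $H^1_y(M)$.

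Concretely this means the following. Let $K\supseteq L$ be finite, and let $K_\infty/K$ be a Lubin--Tate tower or the cyclotomic tower, with group $\Gamma$ and field of norms $\mathbf E\subset\hat K_\infty^\flat$. A prime element $Z$ of $\mathbf E$ identifies $\mathbb D=\Spa F\times_{\Fp}\Spa\mathbf E$ with a finite disjoint union of punctured open unit discs over $F$. The perfection of $\mathbb D$ is the tilt of $Y\times_{\Qp}\Spa\hat K_\infty$ and is a $\Gamma$-torsor over $\cY_K$. On an affinoid perfectoid space, $v$-vector bundles are finite projective modules and have no higher cohomology \cite{KLII,SW}. Hence, for $K=L$, our modules are the vector bundles on the perfection of $\mathbb D$ with commuting actions of $\varphi$ and $\Gamma$, whichever tower is chosen. For a $\Gamma$-stable affinoid $\cU\subset\mathbb D$ let $M(\cU)$ denote the sections over the perfection of $\cU$. Then
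\begin{equation}\label{f:torsor}
H^i(\cU/\Gamma,M)=H^i(\Gamma,M(\cU)).
\end{equation}
Every affinoid in $\mathbb D$ has an open stabilizer, so the sets $\cU/\Gamma$ form a basis of the topology of $Y_K$.

For a representation $V$ of $G_L$ over $F$ we let $\tilde D(V)$ be the $(\varphi_L,\Gamma_L)$-module obtained by descending $V\otimes_F\cO^\flat$ along the $G_L$-torsor $\cX_{\Cp}=(\Spa F\times\Spa\Cp^\flat)/\varphi^{\mathbb Z}\to\cX_L$.

\section{Decompletion in characteristic \texorpdfstring{$p$}{p}}\label{sec:decomp}

In this section and the next two we compute with the cyclotomic tower of $K=L(\mu_{p^s})$. Here $s\geq2$ is so large that $K_\infty/K$ is totally ramified and that the cyclotomic character $\chi$ identifies $\Gamma$ with $1+p^s\Zp$. Define the generator $\gamma$ by $\chi(\gamma)=\exp(p^s)$. Put $K_j=L(\mu_{p^{s+j}})$ and $\epsilon=(1,\zeta_p,\zeta_{p^2},\ldots)\in\Cp^\flat$.

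Let $Z$ correspond to a norm compatible system of prime elements $\pi_j\in K_j$. By \cite[\S3.1]{Ta} and \cite{Win} there is an $\alpha\in(0,1]$ such that
\begin{equation}\label{f:alpha}
|\gamma^{p^j}(\pi_{j+1})/\pi_{j+1}-1|\leq|p|^\alpha\quad\text{and}\quad|(Z^{1/p^j})^\sharp/\pi_j-1|\leq|p|^\alpha\qquad\text{for all }j\geq0.
\end{equation}
In particular $|\gamma Z/Z-1|\leq|p|^\alpha$. By \emph{going up} we mean replacing $K,\gamma,Z,\pi_j$ by $K_m,\gamma^{p^m},Z^{1/p^m},\pi_{m+j}$ for some $m$. This changes neither $\alpha$ nor the perfection of $\mathbb D$. It replaces the ring $\cO(\cU)$ of an affinoid by $\cO(\cU)^{1/p^m}$, and the matrix $U$ of $\gamma$ on a module by
\[
U^{[m]}=U\gamma(U)\cdots\gamma^{p^m-1}(U).
\]

A point $\xi\in\mathbb D$ of type 2 is the supremum norm of a disc $|Z-z|\leq|b|$ with $z,b\in F^\times$ and $|b|\leq|z|$. Its completed residue field $\Omega$ is the completion of $F(u)$, $u=(Z-z)/b$, for the Gauss norm. If $\gamma'\in\Gamma$ satisfies $|\gamma'Z-Z|_\xi/|b|\leq\theta<1$, then $\gamma'$ fixes $\xi$, and
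\begin{equation}\label{f:lipschitz}
|\gamma'f-f|_\xi\leq\theta^{p^j}|f|_\xi\qquad\text{for all }f\in\Omega^{p^j}\text{ and }j\in\mathbb Z.
\end{equation}
Indeed, for $j=0$ this is clear for polynomials in $u$, hence for their quotients and limits. The general case follows by applying Frobenius.

An \emph{annulus} $\cC\subset\mathbb D$ is a subset $\rho_1\leq|Z|\leq\rho_2$ with radii in $|F^\times|$. A basis of $M(\cC)$ is called \emph{good} if the matrix $U$ of $\gamma$ lies in $GL_n(\cO(\cC))$ and $\|U-1\|<1$. A good basis stays good after going up.

\begin{proposition}\label{prop:good}
Let $M$ be a locally free $\cO^\flat$-module of rank $n$ on $\cY_K$, and let $\cC$ be an annulus. After going up, $M(\cC)$ has a good basis. Any two good bases differ, after going up, by a matrix in $GL_n(\cO(\cC))$.
\end{proposition}

We need the underlying estimate on arbitrary affinoids.

\begin{lemma}\label{lem:TS}
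Let $\cU$ be a $\Gamma$-stable affinoid, $A=\cO(\cU)$, and $\tilde A$ the completed perfection of $A$. Let $U\in GL_n(A)$ satisfy $\|U\|\leq1$ and $U^{[l]}\to1$. For all large $m$ there is a $\Gamma$-stable decomposition $\tilde A=A^{1/p^m}\oplus N_m$ of $A^{1/p^m}$-modules, with projections of norm $\leq2$, such that $U\gamma-1$ is bijective on $N_m^n$ with inverse of norm at most $c_0=2\|(\epsilon-1)^{-1}\|$.
\end{lemma}

\begin{proof}
The element $\varepsilon=\epsilon^{1/p^s}$ lies in $\mathbf E$, and $\mathbf E$ is separable over $\Fp((\varepsilon-1))$ \cite{Win}. Hence $1,\varepsilon,\ldots,\varepsilon^{p-1}$ is a basis of $\mathbf E$ over $\mathbf E^p$, and therefore of $A$ over $A^p$. Let $c\geq1$ bound the norms of the corresponding projections. Taking roots gives
\[
A^{1/p^l}=\bigoplus_{a=0}^{p-1}N_{l,a},\qquad N_{l,a}=\varepsilon^{a/p^l}A^{1/p^{l-1}},
\]
with projections of norm $\leq c^{1/p^l}$. So $\tilde A$ is the completed direct sum of $A^{1/p^m}$ and of the $N_{l,a}$ with $l>m$ and $a\neq0$, and all projections have norm $\leq c^{1/p^m}$. This is at most $2$ for large $m$. Let $N_m$ be the completed sum of these $N_{l,a}$. Each $N_{l,a}^n$ is stable under $U\gamma$, because $\chi(\gamma)\equiv1\bmod p$.

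Put $\gamma'=\gamma^{p^l}$. Then $\gamma'\varepsilon=\varepsilon\,\epsilon^{wp^l}$ with $w\in\Zp^\times$. Write $\varepsilon=h(Z)$, so that $h'\neq0$. For large $l$ Taylor's formula gives $|\gamma'Z-Z|=|\epsilon-1|^{p^l}/|h'(Z)|$. By \eqref{f:lipschitz} there is thus a constant $c_1$ such that, at each of the finitely many boundary points of $\cU$,
\[
|\gamma'f-f|\leq c_1^{1/p^l}|\epsilon-1|^p|f|\qquad\text{for }f\in A^{1/p^{l-1}}.
\]
If we identify $N_{l,a}$ with $A^{1/p^{l-1}}$, then $(U\gamma-1)^{p^l}$ becomes
\[
\epsilon^{aw}U^{[l]}\gamma'-1=(\epsilon^{aw}-1)\Bigl(1+\frac{\epsilon^{aw}}{\epsilon^{aw}-1}(U^{[l]}\gamma'-1)\Bigr).
\]
For $a\neq0$ we have $|\epsilon^{aw}-1|=|\epsilon-1|$. Hence, for large $l$, the second factor differs from the identity by an operator of norm $<1$. So $(U\gamma-1)^{p^l}$ has an inverse of norm $\leq\|(\epsilon-1)^{-1}\|$ on $N_{l,a}^n$. Since $\|U\gamma-1\|\leq1$, the same holds for $U\gamma-1$.
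\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:good}]
Put $A=\cO(\cC)$. The projective $\tilde A$-module $M(\cC)$ descends to some $A^{1/p^m}$, which is a finite product of principal ideal domains. So it is free. The constant $c_0$ does not change when we go up. By continuity we may therefore assume that $\gamma$ has matrix $1+\Xi$ with $\|\Xi\|<1/(4c_0)$.

Apply Lemma \ref{lem:TS} to the identity matrix, and let $\pr$ be the projection onto $A^{1/p^m}$. For $B\in1+M_n(N_m)$ the equation $(1+\Xi)\gamma(B)=B\,(1+\pr(\Xi\gamma B))$ is equivalent to
\[
B-1=(\gamma-1)^{-1}\bigl(B\pr(\Xi\gamma B)-\Xi\gamma B\bigr).
\]
The expression in the last bracket is killed by $\pr$, and the right hand side defines a contraction of the ball $\|B-1\|\leq1/2$. Its fixed point gives a basis which is good after going up by $m$.

The transition matrix between two good bases is a $\gamma$-invariant vector in a module of homomorphisms, which again has a good basis. By Lemma \ref{lem:TS} its component in $N_m$ vanishes for large $m$. The same applies to its inverse.
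\end{proof}

\section{The Sen determinant}\label{sec:sen}

\begin{proposition}\label{prop:sen}
To every $(\varphi_L,\Gamma_L)$-module $M$ of rank $n$ over $F$ the construction below attaches a polynomial
\[
P_M(T)=T^n-a_1T^{n-1}+\cdots+(-1)^na_n,\qquad a_i\in\cO(Y_L)^{\varphi_F=p^i},
\]
with the following properties.
\begin{enumerate}
\item[(i)] It does not change under restriction to a finite extension of $L$.
\item[(ii)] The roots of $P_{M\otimes M'}$ are the sums of a root of $P_M$ and a root of $P_{M'}$. Passing to the dual changes the signs of the roots.
\item[(iii)] If $M=\tilde D(\eta)$ for a character $\eta$ of the cyclotomic $\Zp$-extension of $L$, then $P_M=T-p^{-s}\log[\eta(\gamma)]$.
\end{enumerate}
\end{proposition}

\begin{definition}
We call $\Delta(M)=a_n$ the Sen determinant of $M$, and we call $M$ nondegenerate if $\Delta(M)\neq0$. For $M=\tilde D(V)$ we write $P_V$, $\Delta(V)$ and $H^1_y(V)$, and use the same terminology for $V$.
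\end{definition}

Fix an annulus $\cC$ and put $A=\cO(\cC)$. Let $S$ be the ring of functions on the affinoid $\cC/\Gamma\subset Y_K$, and let $S_j=S\otimes_KK_j$. The ring $S\hat\otimes_K\hat K_\infty$ is perfectoid with tilt $\tilde A$ \cite[\S5.3]{KLI}, so its tensor product norm is equivalent to its supremum norm. Tate's estimate for traces \cite[\S3.1]{Ta} therefore gives a constant $c$ with
\begin{equation}\label{f:trace}
\|\Tr_{K_j/K}(x)\|\leq c\,\|p\|^j\|x\|\qquad\text{for all }j\geq0\text{ and }x\in S_j.
\end{equation}

A \emph{lift} of $f\in A$ is a sequence of elements $f_j\in S_j$, given for large $j$, such that
\[
\limsup_j\|f_j-(f^{1/p^j})^\sharp\|<1.
\]
By \eqref{f:sharp}, and because $\limsup\|f^{1/p^j}\|\leq1$, lifts are compatible with sums, products, inverses of invertible matrices and the action of $\gamma$. By \eqref{f:alpha} each $f=\sum_ic_iZ^i$ has the \emph{standard lift} $f_j=\sum_i[c_i^{1/p^j}]\pi_j^i$. If $\|f\|\leq1$, then at every point the standard lift satisfies
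\begin{equation}\label{f:standard}
|f_j-(f^{1/p^j})^\sharp|\leq|p|^\alpha\qquad\text{and}\qquad|\mathrm N_{K_{j+1}/K_j}(f_{j+1})-f_j|\leq|p|^\alpha .
\end{equation}
For the second inequality note that both terms are congruent to $f_{j+1}^p$.

\begin{lemma}\label{lem:cyclic}
Let $U\in M_n(A)$ with $\|U\|\leq1$, let $(U_j)$ be a lift of $U$, and put
\[
\Pi_j=U_j\gamma(U_j)\cdots\gamma^{p^j-1}(U_j).
\]
The polynomials $\det(T-\Pi_j)$ lie in $S[T]$ and converge to a polynomial $Q_U$, which does not depend on the lift.
\end{lemma}

\begin{proof}
Passing to exterior powers, it suffices to treat the trace of $\Pi_j$. It equals $\tau_j(U_j)$, where for a matrix $B$ over $S_j$ we put
\[
\tau_j(B)=\sum_{w:\,\mathbb Z/p^j\to\{1,\ldots,n\}}\ \prod_{a\in\mathbb Z/p^j}\gamma^a(B_{w(a),w(a+1)}).
\]
Rotating the word $w$ amounts to applying a power of $\gamma$ to its term. So an orbit of length $p^{j-i}$ contributes the trace from $S_{j-i}$ to $S$ of any one of its terms. In particular $\tau_j(B)\in S$.

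Suppose that $\|B\|\leq1$ and $\|B'\|\leq\theta<1$. Expand $\tau_j(B+B')-\tau_j(B)$ as a sum over words with a nonempty set of marked positions, at which $B'$ is used. A marked word whose orbit has length $p^{j-i}$ has at least $p^i$ marks. Hence \eqref{f:trace} gives
\[
\|\tau_j(B+B')-\tau_j(B)\|\leq c\max_{0\leq i\leq j}\|p\|^{j-i}\theta^{p^i},
\]
which tends to $0$ as $j\to\infty$. Thus $\tau_j(U_j)-\tau_j(U'_j)\to0$ for any two lifts.

Now take the standard lift. In $\tau_{j+1}(U_{j+1})$ the orbits of full length contribute an element of norm $\leq c\|p\|^{j+1}$. The other words have period $p^j$. Their sum is $\tau_j(U'_j)$, where $U'_j$ arises from $U_{j+1}$ by applying $\mathrm N_{K_{j+1}/K_j}$ to each entry. By \eqref{f:standard} the sequence $(U'_j)$ is a lift of $U$. Hence $\tau_{j+1}(U_{j+1})-\tau_j(U_j)\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sen}]
At first let $M$ be any locally free $\cO^\flat$-module of rank $n$ on $\cY_L$. Let $U$ be the matrix of $\gamma$ in a good basis of $M(\cC)$. The freedom in the choice of lifts gives the following rules.
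\begin{itemize}
\item[(a)] If $U'=B^{-1}U\gamma(B)$ with $B\in GL_n(A)$ and $\|U'\|\leq1$, then $Q_{U'}=Q_U$. Indeed, the lift $B_j^{-1}U_j\gamma(B_j)$ replaces $\Pi_j$ by a conjugate.
\item[(b)] Going up by $m$ raises the roots of $Q_U$ to the power $p^m$. Indeed, the lift $U_j\gamma(U_j)\cdots\gamma^{p^m-1}(U_j)$ of $U^{[m]}$ replaces $\Pi_j$ by $\Pi_j^{p^m}$.
\item[(c)] Raising the entries of $U$ to the power $p$ raises the roots of $Q_U$ to the power $p$. Indeed, the lift $(U_{j-1})_j$ replaces $\Pi_j$ by $\Pi_{j-1}^p$.
\end{itemize}

By \eqref{f:lipschitz} the operator $U\gamma-1$ on $A^n$ has norm $\theta<1$. Its $p^j$-th power is $U^{[j]}\gamma^{p^j}-1$, so $\|U^{[j]}-1\|\leq\theta^{p^j}$. For the standard lift, $\Pi_j$ differs from $((U^{[j]})^{1/p^j})^\sharp$ by at most $\|p\|^\alpha$. Hence $\|\Pi_j-1\|\leq\max(\theta,\|p\|^\alpha)$ for all $j$, and $T-1$ is topologically nilpotent in the finite free $S$-algebra $S[T]/(Q_U)$. We define $P_M$ on $\cC/\Gamma$ as the characteristic polynomial of multiplication by $p^{-s}\log T$ on this algebra.

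By (a), (b) and Proposition \ref{prop:good} this polynomial depends neither on $K$ nor on the good basis. The abelian group $\Gal(K_\infty/L)$ preserves $A$ and transports good bases and lifts. So the polynomial is invariant under $\Gal(K/L)$. It is compatible with shrinking $\cC$, and we obtain $P_M\in\cO(Y_L)[T]$.

By transport of structure $P_{\varphi_F^*M}=\varphi_F(P_M)$. By (c), pullback along the absolute Frobenius $\varphi\varphi_F$ multiplies the roots of $P_M$ by $p$. If $\varphi^*M\cong M$, it follows that $\varphi_F(a_i)=p^ia_i$.

For (i) choose $s$ large enough for both fields. Then a good basis and its lifts serve for the larger field as well. For (ii) use the lifts $U_j\otimes U'_j$ and ${}^tU_j^{-1}$. In (iii) we have $U=\eta(\gamma)$ and $\Pi_j=[\eta(\gamma)]$.
\end{proof}

\begin{remark}\label{rem:unit}
After going up sufficiently far, $Q_U(1)$ is a unit multiple of $\Delta(M)$ in $S$.
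\end{remark}

\begin{proof}
By (b) the roots of $Q_U$ then are uniformly as close to $1$ as we wish. So $\log(T)/(1-T)$ is a unit in $S[T]/(Q_U)$.
\end{proof}

\begin{remark}\label{rem:twist}
Among the twists of $M$ by characters of the cyclotomic $\Zp$-extension at most $n$ are degenerate.
\end{remark}

\begin{proof}
By (ii) and (iii) the twist by $\eta$ has Sen determinant $\pm P_M(-p^{-s}\log[\eta(\gamma)])$. The map $\eta\mapsto\log[\eta(\gamma)]$ is injective \cite{FF}, and the functions on a component of $Y_L$ form an integral domain.
\end{proof}

\section{An index formula}\label{sec:index}

\begin{theorem}\label{thm:index}
Let $M$ be a $(\varphi_L,\Gamma_L)$-module over $F$, and let $\cU\subset\mathbb D$ be a $\Gamma$-stable affinoid.
\begin{enumerate}
\item[(i)] If $M$ is nondegenerate, then $\gamma-1$ is injective on $M(\cU)$, and the dimension of its cokernel is the number of zeros of $\Delta(M)$ in $\cU/\Gamma$.
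\item[(ii)] If $M$ is degenerate and $\cU$ is the orbit of a closed disc, then $\gamma-1$ is not bijective on $M(\cU)$.
\end{enumerate}
\end{theorem}

We begin with some reductions. Going up by $m$ replaces $\gamma-1$ by its $p^m$-th power. By (F1) it multiplies the number of zeros by $p^m$. So it does not affect the truth of the theorem.

We call a point $\xi$ of type 2, given by $z$ and $b$, \emph{wide} if
\[
\theta_\xi:=|z/b|\,|p|_\xi^\alpha<1.
\]
Going up by $m$ replaces $|z/b|$ by $|z/b|^{1/p^m}$, so every point of type 2 eventually becomes wide. Choose an annulus $\cC$ containing $\cU$ in its interior. By Proposition \ref{prop:good}, Lemma \ref{lem:TS} and Remark \ref{rem:unit} we may assume the following:
\begin{itemize}
\item[--] $M(\cC)$ has a good basis, with matrix $U$, and $Q_U(1)$ is a unit multiple of $\Delta(M)$;
\item[--] the operator $\partial=U\gamma-1$ on $\cO(\cU)^n$ has the same kernel and cokernel as $\gamma-1$ on $M(\cU)$;
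\item[--] all boundary points of $\cU$ are wide.
\end{itemize}

We approximate $\partial$ by finite matrices. The ring $A=\cO(\cC)$ is free over $A^{p^j}$ with basis $Z^a$, $0\leq a<p^j$. Let $\gamma_j$ be the $A^{p^j}$-linear endomorphism of $A$ which agrees with $\gamma$ on this basis, and hence on all polynomials over $F$ of degree $<p^j$. Put
\[
\partial_j=U\gamma_j-1\qquad\text{and}\qquad\delta_j=\bigl({\det}_{A^{p^j}}\partial_j\bigr)^{1/p^j}\in A .
\]
By base change $\partial_j$ acts on $\cO(\cU)^n$, and on $\Omega^n$ for the completed residue field $\Omega$ of any wide point $\xi\in\cC$. The powers $u^a$, $0\leq a<p^j$, of $u=(Z-z)/b$ form an orthonormal basis of $\Omega$ over $\Omega^{p^j}$, and $\gamma_j$ agrees with $\gamma$ on them. So \eqref{f:lipschitz} gives
\begin{equation}\label{f:approx}
\|\partial-\partial_j\|\leq\theta_\xi^{p^j}\qquad\text{on }\Omega^n.
\end{equation}

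In the next two lemmas we fix a wide point $\xi\in\cC$ and put $\theta=\theta_\xi\geq|p|$. A congruence modulo $\theta$ means a congruence modulo the elements of absolute value $\leq\theta$. The completed perfection of $\Omega$ has an untilt $\Omega^\sharp$ over $\hat K_\infty$, on which $\Gamma$ acts. Let $\kappa\subset\Omega^\sharp$ be the completed residue field of $S$ at the image of $\xi$, and put $\kappa_j=\kappa K_j$. By \eqref{f:sharp} and \eqref{f:alpha} we have
\begin{equation}\label{f:uj}
u_j:=\frac{\pi_j-[z^{1/p^j}]}{[b^{1/p^j}]}\equiv(u^{1/p^j})^\sharp\mod\theta .
\end{equation}

\begin{lemma}\label{lem:basis}
The elements $u_j^a$, $0\leq a<p^j$, form an orthonormal basis of $\kappa_j$ over $\kappa$. For every $f\in\Omega$ with $|f|\leq1$ the element $f^\sharp$ is congruent modulo $\theta$ to an element of $\kappa$.
\end{lemma}

\begin{proof}
By (F2) every element of $W(o_F)\otimes_{W(k)}o_K$ is a series $\sum_{i\geq0}[c_i](\pi_0-[z])^i$ with $c_i\in o_F$. Its image in $\kappa$ is $\sum_i[c_ib^i]u_0^i$, and quotients of such elements are dense in $\kappa$. By \eqref{f:uj} the residue class of $u_0$ is the class $\bar u$ of $u$, which is transcendental over $k_F$. Hence the residue field of $\kappa$ is $k_F(\bar u)$. The class of $u_j$ is $\bar u^{1/p^j}$, which has degree $p^j$ over this field, while $[\kappa_j:\kappa]\leq p^j$. This proves the first claim. For the second, approximate $f$ by a quotient of polynomials in $o_F[u]$ whose denominator has absolute value $1$. Then replace $u$ by $u_0$ and the coefficients by their Teichm\"uller lifts.
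\end{proof}

\begin{lemma}\label{lem:key}
The following are equivalent:
\begin{enumerate}
\item[(i)] $|Q_U(1)|_\xi\neq0$;
\item[(ii)] there is a $c>0$ such that $|\partial_jx|\geq c|x|$ for all $x\in\Omega^n$ and all large $j$.
\end{enumerate}
If these conditions hold, then $|\delta_j|_\xi=|Q_U(1)|_\xi$ for all large $j$.
\end{lemma}

\begin{proof}
Let $v_1,\ldots,v_n$ be the standard basis. Let $G_j$ be the matrix of $\partial_j$ over $\Omega^{p^j}$ in the orthonormal basis $u^av_i$. It is integral, of size $np^j$. Let $e_{j,i}\in[0,\infty]$, $1\leq i\leq np^j$, be the values of $-\log|\ |$ on its elementary divisors. Put $\beta=-\log\theta>0$ and
\[
\ell_j=p^{-j}\sum_i\min(e_{j,i},\,p^j\beta).
\]

\emph{Comparison with characteristic zero.} Let $(U_j)$ be the standard lift of $U$. Let $G'_j$ be the matrix of the $\kappa$-linear operator $U_j\gamma-1$ on $\kappa_j^n$ in the basis $u_j^av_i$. After base change from $\kappa$ to $\kappa_j$ the operator $U_j\gamma$ permutes $p^j$ blocks cyclically, and its $p^j$-th power is $\Pi_j$. Hence
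\[
\det G'_j=\pm\det(1-\Pi_j).
\]
The entries of $G_j$ are the coefficients of the vectors $(U\gamma-1)(u^av_i)$ in the basis $u^{a'}v_{i'}$. Take $p^j$-th roots of these identities and apply $\sharp$. By \eqref{f:standard} and \eqref{f:uj} we find that, modulo $\theta$, the vector $(U_j\gamma-1)(u_j^av_i)$ is the combination of the $u_j^{a'}v_{i'}$ with coefficients taken from $(G_j^{1/p^j})^\sharp$. Lemma \ref{lem:basis} now gives
\[
G'_j\equiv(G_j^{1/p^j})^\sharp\mod\theta .
\]
Modulo $\theta$ the map $\sharp$ is an isomorphism between the valuation rings of $\Omega^\sharp$ and of its tilt. So $G'_j$ and $G_j^{1/p^j}$ have the same elementary divisors of absolute value $>\theta$. Therefore
\begin{equation}\label{f:length}
-\log|\det(1-\Pi_j)|\geq\ell_j .
\end{equation}
If $e_{j,i}<p^j\beta$ for all $i$, then both sides are equal to $-\log|\delta_j|$.

\emph{Comparison of consecutive levels.} Viewed as an $\Omega^{p^{j+1}}$-linear map, $\partial_j$ has the elementary divisors of $G_j$, each repeated $p$ times. By \eqref{f:approx} we have $\|\partial_{j+1}-\partial_j\|\leq\theta^{p^j}$. Hence
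\[
\ell_j=p^{-j-1}\sum_i\min(e_{j+1,i},\,p^j\beta),
\]
and consequently
\begin{equation}\label{f:jump}
\ell_{j+1}-\ell_j\geq(1-p^{-1})\,\beta\cdot\#\{i:e_{j+1,i}\geq p^{j+1}\beta\}.
\end{equation}

Assume (i). Since $\det(1-\Pi_j)\to Q_U(1)$, the sequence $\ell_j$ is bounded by \eqref{f:length}. By \eqref{f:jump} there is then an index $j_0$ with $e_{j_0,i}<p^{j_0}\beta$ for all $i$. This means that $|\partial_{j_0}x|\geq c|x|$ for some $c>\theta^{p^{j_0}}$. By \eqref{f:approx} the same bound holds for all $j\geq j_0$, which is (ii).

Assume (ii). Then $e_{j,i}\leq-\log c<p^j\beta$ for large $j$, and hence $|\det(1-\Pi_j)|=|\delta_j|\geq c^n$. So the limit $Q_U(1)$ is nonzero at $\xi$, and these absolute values are eventually equal to $|Q_U(1)|$.
\end{proof}

\begin{lemma}\label{lem:zeros}
Let $M$ be nondegenerate. Then $|Q_U(1)|_\xi\neq0$ at every wide point $\xi\in\cC$. For large $j$ the number of zeros of $\delta_j$ in $\cU$ equals the number of zeros of $Q_U(1)$ in $\cU/\Gamma$.
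\end{lemma}

\begin{proof}
We work on one component. Write $Q_U(1)=[c]\pi_0^r(1+h)\prod_i(\pi_0-[z_i])$ as in (F2), and put $g=cZ^r\prod_i(Z-z_i)$. At a wide point we have $|Z-z_i|\geq|b|>|Z||p|^\alpha$. So \eqref{f:sharp} and \eqref{f:alpha} give $|\pi_0-[z_i]|=|Z-z_i|$, and hence
\[
|Q_U(1)|_\xi=|g|_\xi\neq0\qquad\text{for all wide }\xi\in\cC.
\]
By \eqref{f:alpha} the preimage in $\mathbb D$ of the zero of $\pi_0-[z_i]$ lies in the disc $|Z/z_i-1|\leq|p|^\alpha$. This disc contains no wide point, hence no boundary point of $\cU$. So it is contained in $\cU$ or disjoint from it. Thus $Q_U(1)$ has as many zeros in $\cU/\Gamma$ as $g$ has in $\cU$.

Each component of $\cU$ is a closed disc or annulus with finitely many open discs removed. For a nonzero function $f$ on $\cC$, the number of zeros in $\cU$ is the sum of the slopes of $\log|f|$ along the finitely many segments of the Berkovich disc which leave $\cU$. On each segment $\log|f|$ is a convex function of the logarithm of the radius. Choose the segments with endpoints of type 2, and so short that $\log|g|$ is affine on them and that their points of type 2 are wide. By Lemma \ref{lem:key}, for large $j$ we have $|\delta_j|=|g|$ at the endpoints and at one interior point of each segment. By convexity $|\delta_j|=|g|$ on the whole segment. So $\delta_j$ and $g$ have the same number of zeros in $\cU$.
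\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
(i) Let $h$ be the number of zeros of $\Delta(M)$ in $\cU/\Gamma$. The norm of $\cO(\cU)^n$ is the maximum over the boundary points. So Lemmas \ref{lem:key} and \ref{lem:zeros} give a $c>0$ with $\|\partial_jx\|\geq c\|x\|$ on $\cO(\cU)^n$ for all large $j$. The ring $\cO(\cU)^{p^j}$ is a finite product of principal ideal domains. Hence the cokernel of $\partial_j$ has the same dimension as $\cO(\cU)^{p^j}/(\delta_j^{p^j})$, which is $h$ for large $j$ by Lemma \ref{lem:zeros}.

By \eqref{f:approx} we may fix such a $j$ with $\|\partial-\partial_j\|<c/2$. Lifting an almost orthogonal basis of the cokernel, we find a complement $N$ of the closed image of $\partial_j$ such that $\|\partial_jx+v\|\geq\frac12\|\partial_jx\|$ for all $x$ and all $v\in N$. The map $(x,v)\mapsto\partial_jx+v$ is an isomorphism $\cO(\cU)^n\oplus N\to\cO(\cU)^n$. The map $(x,v)\mapsto\partial x+v$ arises from it by composition with an operator at distance $<1$ from the identity, and so is an isomorphism too. Hence $\partial$ is injective with cokernel of dimension $h$.

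(ii) Suppose that $\partial$ is bijective on $\cO(\cU)^n$. Each of the discs making up $\cU$ has a wide boundary point $\xi$ and is therefore $\gamma$-stable. By the open mapping theorem and \eqref{f:approx}, there is a $c>0$ with $|\partial_jx|_\xi\geq c|x|_\xi$ for large $j$ and all vectors $x$ of functions on this disc. Since $\partial_j$ is $\Omega^{p^j}$-linear, the inequality extends to vectors of fractions, and by density to $\Omega^n$. As $Q_U(1)=0$, this contradicts Lemma \ref{lem:key}.
\end{proof}

\section{Cohomology: the local summands}\label{sec:coh}

From now on the choice of a tower plays no role in the statements, unless we mention one.

\begin{theorem}\label{thm:main}
Let $M$ be a $(\varphi_L,\Gamma_L)$-module over $F$.
\begin{enumerate}
\item[(i)] Let $M$ be nondegenerate. For every open $\cW\subseteq X_L$ we have $H^i(\cW,M)=0$ if $i\neq1$, and passage to the stalks gives an isomorphism
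\[
H^1(\cW,M)\xrightarrow{\ \cong\ }\bigoplus_{y\in\cW}H^1_y(M).
\]
Here $H^1_y(M)$ vanishes unless $y$ is a zero of $\Delta(M)$, and then it has dimension $\ord_y\Delta(M)$.
\item[(ii)] If $M$ is degenerate, there is no nonempty open subset of $X_L$ on which all the sheaves $\mathscr H^i(M)$ vanish.
\item[(iii)] If $L'/L$ is finite and $y'\in X_{L'}$ lies above a classical point $y$, then restriction induces an isomorphism $H^1_y(M)\cong H^1_{y'}(M|_{L'})$.
\end{enumerate}
\end{theorem}

\begin{proof}
Classical points have algebraically closed residue fields. So the finite \'etale map $Y_{L'}\to Y_L$ is a local isomorphism at each of them. The map $\cY_L\to\cX_L$ is a local isomorphism everywhere. This proves (iii).

By \eqref{f:torsor} the cohomology of $M$ on $\cU/\Gamma\subset Y_K$ is the kernel and cokernel of $\gamma-1$ on $M(\cU)$. Every nonempty open subset of $X_L$ contains an isomorphic copy of $\cU/\Gamma$ for the orbit $\cU$ of some small disc. Thus (ii) follows from Theorem \ref{thm:index}(ii).

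Now let $M$ be nondegenerate. By Theorem \ref{thm:index}(i) the cohomology sheaves of $M$ on $Y_K$ vanish in degrees other than $1$. In degree $1$ the sheaf is supported on the closed discrete set of zeros of $\Delta(M)$, so it is a sum of skyscraper sheaves. By the Leray spectral sequence, the cohomology of any quasicompact open subset is concentrated in degree $1$ and is the sum of the stalks. Applying this to a set $\cU/\Gamma$ which contains only one of the zeros gives the dimensions of the stalks.

Let $\cW\subset Y_L$ be quasicompact open, with preimage $\cW'\subset Y_K$. The group $\Gal(K/L)$ permutes the classical points freely. Hence $H^1(\cW',M)$, being the sum of the stalks, is induced from the trivial subgroup. By the Hochschild--Serre spectral sequence $H^*(\cW,M)$ is concentrated in degree $1$, and its dimension is the number of zeros of $\Delta(M)$ in $\cW$. The argument of the preceding paragraph now applies on $X_L$, where there are only finitely many zeros, and proves (i).
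\end{proof}

To pass to Galois cohomology we use the following well known comparison.

\begin{lemma}\label{lem:herr}
For a representation $V$ of $G_L$ over $F$ there is a natural isomorphism $H^*(G_L,V)\cong H^*(\cX_L,\tilde D(V))$, compatible with cup products.
\end{lemma}

\begin{proof}
By the Cartan--Leray spectral sequence it suffices to show, for every profinite set $\Sigma$, that the cohomology of $\cO^\flat$ on $\cX_{\Cp}\times\Sigma$ is the space $C(\Sigma,F)$ of continuous functions, placed in degree $0$. Put $F_0=\Fp((\varpi))\subset F$. Let $\mathcal A_I$ be the ring of Laurent series $\sum c_i\varpi^i$ over $\Cp^\flat$ which converge for radii in the interval $I$. Gluing the two ends of a fundamental annulus, we see that the cohomology in question is computed by applying $C(\Sigma,F)\hat\otimes_{F_0}-$ to
\[
\varphi-1:\mathcal A_{[r^p,r]}\longrightarrow\mathcal A_{[r^p,r^p]},\qquad\textstyle\sum x_i\varpi^i\longmapsto\sum(x_i^p-x_i)\varpi^i .
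\]
This map has kernel $F_0$. It is surjective, because $x^p-x=c$ has a root with $|x|=\min(|c|,|c|^{1/p})$. Finally, a short exact sequence of Banach spaces over $F_0$ splits.
\end{proof}

\begin{corollary}\label{cor:galois}
Let $V$ be a nondegenerate representation of dimension $n$. Then $H^0(G_L,V)=H^2(G_L,V)=0$, and there is a decomposition
\[
H^1(G_L,V)=\bigoplus_{y\in X_L}H^1_y(V),\qquad\dim_FH^1_y(V)=\ord_y\Delta(V),\qquad\sum_y\ord_y\Delta(V)=nd,
\]
which is functorial in $V$.
\end{corollary}

\begin{proof}
Combine Theorem \ref{thm:main}, Lemma \ref{lem:herr} and (F1).
\end{proof}

For example, let $V_0$ be a representation over a finite subfield of $F$, and let $\eta$ be a nontrivial character of the cyclotomic $\Zp$-extension. Then $P_{V_0}=T^n$ by Proposition \ref{prop:sen}(i), so $V_0\otimes\eta$ is nondegenerate. Since Euler characteristics are constant in families, the corollary contains Tate's formula for $V_0$.

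\begin{corollary}\label{cor:LT}
Let $V$ be nondegenerate, and consider a Lubin--Tate tower of $L$ with group $\Gamma_L\cong o_L^\times$. Let $\cC$ be the set $\rho^q\leq|Z|\leq\rho$ in one component of $\mathbb D$, where $\rho$ is such that $\Delta(V)$ has no zero on the image of the circle $|Z|=\rho$. Then
\[
H^i(G_L,V)\cong H^i(\Gamma_L,\tilde D(V)(\cC))\qquad\text{for all }i\geq0.
\]
\end{corollary}

\begin{proof}
Each zero of $\Delta(V)$ on $X_L$ has exactly one preimage in $\cC/\Gamma_L$. By \eqref{f:torsor} and Theorem \ref{thm:main} both sides are the sum of the same stalks.
\end{proof}

\begin{corollary}\label{cor:duality}
Let $V$ and $V'$ be nondegenerate. The cup product $H^1_y(V)\times H^1_{y'}(V')\to H^2(G_L,V\otimes V')$ vanishes if $y\neq y'$. In particular, local Tate duality is the orthogonal sum of perfect pairings
\[
H^1_y(V)\times H^1_y(V^*(1))\longrightarrow F.
\]
\end{corollary}

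\begin{proof}
By Theorem \ref{thm:main} a class in $H^1_y(V)$ restricts to zero on $X_L\setminus\{y\}$. So it comes from cohomology with support in $\{y\}$. The product of two classes with disjoint supports is zero. By Proposition \ref{prop:sen} we have $\Delta(V^*(1))=\pm\Delta(V)$. The last assertion follows because the Tate pairing on the whole of $H^1$ is perfect. (Duality over $F$ follows from the finite case by base change and passage to the limit: $G_L$ stabilizes a lattice in $V$, and acts through a finite group on its reduction modulo each power of $\varpi$.)
\end{proof}

\begin{corollary}\label{cor:ext}
If the resultant $\mathrm{Res}(P_V,P_{V'})$ is nonzero, then $\mathrm{Ext}^1_{G_L}(V,V')$ is canonically a direct sum over its zeros $y\in X_L$, with summands of dimension $\ord_y\mathrm{Res}(P_V,P_{V'})$.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:sen}(ii) the resultant is $\pm\Delta(V^*\otimes V')$.
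\end{proof}

The equation $P_V=0$ defines a spectral curve in the total space of the line bundle of degree $d$ on $X_L$. The last corollary says that extensions of Galois representations are accounted for by the intersections of their spectral curves.

\section{Families of mixed characteristic}\label{sec:family}

In this section $p\neq2$. Let $R$ be a pseudoaffinoid algebra, that is, a complete Tate $\Zp$-algebra with a ring of definition $R_0$ formally of finite type over $\Zp$. The analytic locus of any framed Galois deformation ring is covered by the spectra of such algebras. Let $\mathbb V$ be a finite projective $R$-module with a continuous action of $G_L$. We fix a maximal ideal $x$ of $R$ containing $p$. Then $R/x$ is a local field of characteristic $p$. We take for $F$ its completed algebraic closure and put $V=\mathbb V\otimes_RF$.

A \emph{$p$-adic point} is a continuous homomorphism $R\to E$ to a finite extension of $\Qp$ which contains a normal closure of $L$. For such a point put $V_E=\mathbb V\otimes_RE$. For an embedding $\sigma:L\to E$ and $r\geq1$ put
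\[
N_{\sigma,r}=\ker\bigl(H^1(G_L,V_E)\longrightarrow H^1(G_L,V_E\otimes_{\sigma,L}B_{dR}^+/t^r)\bigr).
\]

\begin{theorem}\label{thm:family}
Assume that $V$ is nondegenerate. After replacing $R$ by an affinoid \'etale neighbourhood of $x$, the formation of $H^1(G_L,\mathbb V)$ commutes with base change, and there is a decomposition
\[
H^1(G_L,\mathbb V)=\bigoplus_y\mathbb H_y
\]
into free $R$-modules, indexed by the zeros of $\Delta(V)$, with the following properties.
\begin{enumerate}
\item[(i)] $\mathbb H_y\otimes_RF=H^1_y(V)$.
\item[(ii)] For every $p$-adic point and every $\sigma$ there is an index $y$ such that $\mathbb H_{y'}\otimes_RE\subseteq N_{\sigma,r}$ for all $y'\neq y$ and all $r\geq1$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:BK}
At every $p$-adic point of this neighbourhood each of the following subspaces of $H^1(G_L,V_E)$ is the direct sum of its intersections with the $\mathbb H_y\otimes_RE$:
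\begin{enumerate}
\item[(i)] the Bloch--Kato subspace $H^1_g(G_L,V_E)$, if $V_E$ is de Rham;
\item[(ii)] the subspace $H^1_{an}(G_L,V_E)$ of $L$-analytic extensions, if $V_E$ is $L$-analytic with respect to an embedding $\sigma_0:L\to E$.
\end{enumerate}
\end{corollary}

\begin{proof}
By the theorem each $N_{\sigma,r}$ has the stated property, and the property passes to intersections. We have $H^1_g=\bigcap_{\sigma,r}N_{\sigma,r}$ by \cite[Lem.\ 3.8.1]{BK}, since $H^1(G_L,V_E\otimes_{\Qp}t^rB_{dR}^+)=0$ for large $r$. A representation is $L$-analytic if its tensor product with $\Cp$ along each $\sigma\neq\sigma_0$ is trivial. Hence $H^1_{an}=\bigcap_{\sigma\neq\sigma_0}N_{\sigma,1}$.
\end{proof}

For the proof of the theorem we use the cyclotomic tower of $L$. Its group $\Gamma$ is procyclic, and $\gamma$ now denotes any generator. Let $k$ be the residue field of the tower and $\varpi$ a pseudo-uniformizer of $R$. We recall the following from \cite[Thm.\ 1.1]{Bel1} and \cite[Thm.\ 1.1, \S2]{Bel2}.

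Let $Z$ be a lift of a prime element $\bar Z$ of the field of norms to its Cohen ring in $W(\Cp^\flat)$. For large $a$ the group $\Gamma$ acts on the ring $\Lambda$ of functions on the relative annulus
\[
\cC:\quad|Z|^{pa}\leq|\varpi|\leq|Z|^a
\]
over $R\otimes W(k)$. This ring maps equivariantly to the rational localization $\tilde\Lambda$ of $R_0\hat\otimes W(o_{\Cp^\flat})$ defined by the same inequalities for $[\bar Z]$. There is a finite projective $\Lambda$-module $D$ with $\Gamma$-action, functorial in $\mathbb V$, and an equivariant isomorphism $\tilde\Lambda\otimes_\Lambda D\cong\tilde\Lambda\otimes_R\mathbb V$. For varying $a$ these modules are the restrictions of a $(\varphi,\Gamma)$-module, whose Herr complex is perfect and computes Galois cohomology. Applying the functor to extensions gives, for large $a$, a map
\begin{equation}\label{f:edge}
H^1(G_L,\mathbb V)\longrightarrow H^1(\Gamma,D)=D/(\gamma-1)D,
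\end{equation}
through which the natural map to $H^1(G_L,\tilde\Lambda\otimes_R\mathbb V)$ factors.

\begin{lemma}\label{lem:spread}
Let $\Phi$ be a continuous linear map between direct summands of orthonormalizable Banach $R$-modules. If $\Phi$ is bijective modulo $x$, it is bijective over a rational neighbourhood of $x$.
\end{lemma}

\begin{proof}
Lift the inverse to a continuous map $\Psi$, and let $f_1,\ldots,f_l$ generate $x$. By the open mapping theorem $\Phi\Psi-1$ and $\Psi\Phi-1$ have the form $\sum f_i\Phi_i$ with bounded operators $\Phi_i$. They have norm $<1$ over the locus where all $|f_i|$ are bounded by a sufficiently high power of $|\varpi|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
Galois cohomology of $\mathbb V$ is computed by a perfect complex whose formation commutes with base change. By Corollary \ref{cor:galois} its fibre at $x$ is concentrated in degree $1$. So, near $x$, the module $H^1(G_L,\mathbb V)$ is free and commutes with base change.

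\emph{The fibre at $x$.} The annulus $\cC_F$ is a fundamental domain for $\varphi$. Choose $a$ such that its boundary circles contain no point above a zero of $\Delta(V)$. The preimage in $\cC_F$ of each zero $y$ is then one $\Gamma$-orbit of $F$-rational points. Choose pairwise disjoint $\Gamma$-stable neighbourhoods $\cU_y\subset\cC_F$ of these orbits, each a finite union of closed discs.

Let $\cU$ be $\cC_F$ or one of the $\cU_y$. The base change of $D_F(\cU)$ to the perfection is $\tilde D(V)(\cU)$. Apply Lemma \ref{lem:TS} to a small open subgroup of $\Gamma$. It shows that, for large $m$, a power of $\gamma$ minus the identity is bijective on the quotient of $\tilde D(V)(\cU)$ by $D_F(\cU)\otimes\cO(\cU)^{1/p^m}$. Hence so is $\gamma-1$. The Frobenius $\varphi^m$ identifies this submodule with the sections of the $(\varphi,\Gamma)$-module over the preimage of $\cU$. So we replace $a$ by $p^ma$ and the $\cU_y$ by their preimages. Then $\gamma-1$ on $D_F(\cU)$ computes the cohomology of $\tilde D(V)$ on $\cU/\Gamma$. By Theorem \ref{thm:main} it is injective, and its cokernel is $H^1(G_L,V)$ for $\cU=\cC_F$ and $H^1_y(V)$ for $\cU=\cU_y$.

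\emph{Spreading out.} The centres and radii of the discs can be defined over a finite separable extension of $R/x$ containing $k$. Passing to an \'etale neighbourhood we lift them to $R$. After shrinking, we obtain disjoint relative discs in $\cC$, and we keep the notation $\cU_y$ for their unions. A function on a relative disc which is power bounded on the fibre at $x$ is power bounded over a neighbourhood of $x$. So we may assume that $\gamma$ maps each $\cU_y$ into itself.

For $\cU=\cC$ or $\cU=\cU_y$ put $H(\cU)=D(\cU)/(\gamma-1)D(\cU)$. Let $\iota:R^h\to D(\cU)$ lift a basis of the cokernel at $x$, and apply Lemma \ref{lem:spread} to $(\gamma-1,\iota):D(\cU)\oplus R^h\to D(\cU)$. After shrinking, $H(\cU)$ is therefore free of finite rank and commutes with base change. The maps
\begin{equation}\label{f:family}
H^1(G_L,\mathbb V)\longrightarrow H(\cC)\longrightarrow\bigoplus_yH(\cU_y),
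\end{equation}
given by \eqref{f:edge} and by restriction, are isomorphisms at $x$. So they are isomorphisms after shrinking once more. Let $\mathbb H_y$ be the preimage of $H(\cU_y)$. Then (i) holds.

\emph{The $p$-adic points.} Fix $R\to E$ and $\sigma$. Choose $m$ such that $(\bar Z^{1/p^m})^\sharp\in\Cp$ and the image of $\varpi$ in $E$ satisfy the inequalities defining $\cC$. Power boundedness is insensitive to nilpotents. So, for each $r$, the map $1\otimes\varphi^{-m}$ extends to a $G_L$-equivariant homomorphism
\[
\tilde\Lambda\longrightarrow\mathcal B:=E\otimes_{\sigma,L}B_{dR}^+/t^r .
\]
Let $J$ be the kernel of the induced map $\Lambda_E\to\mathcal B$. It is $\Gamma$-stable and contains $([\epsilon]^{p^l}-1)^r$ for large $l$. This element is nonzero on every component of $\cC_E$, so $\Lambda_E/J$ is finite dimensional over $E$. Each of its maximal ideals is the contraction of a maximal ideal of $\mathcal B$, and $G_L$ permutes the latter transitively. Hence the support of $\Lambda_E/J$ is a single finite $\Gamma$-orbit, which does not depend on $r$. By the property of \eqref{f:edge}, the map defining $N_{\sigma,r}$ factors through
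\[
H(\cC)_E\longrightarrow D_E/\bigl(JD_E+(\gamma-1)D_E\bigr).
\]
If the orbit meets some $\cU_y$, it lies in $\cU_y$. The last map then factors through $H(\cU_y)_E$, which proves (ii). Otherwise $J$ generates the unit ideal on all the discs. Since $\Lambda_E$ has dense image in the functions on a disjoint union of closed discs, $JD_E$ is dense in $\bigoplus_yD(\cU_y)_E$. By \eqref{f:family} it therefore maps onto the finite dimensional space $H(\cC)_E$. In this case $N_{\sigma,r}$ is all of $H^1(G_L,V_E)$, and (ii) holds for any $y$.
\end{proof}

\end{document}
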